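# Ext-vanishing and the Euler–Poincaré formula for Archimedean Gan–Gross–Prasad pairs

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $(\mathrm{GL}_{n+1},\mathrm{GL}_n)$ over $\mathbb R$ and $\mathbb C$, Wu and Zhang proved homological finiteness, an Euler–Poincaré formula, and Ext-vanishing for irreducible generic representations. We prove homological finiteness for every Archimedean Bessel, Fourier–Jacobi and Rankin–Selberg pair. For all these pairs we prove Ext-vanishing for all standard modules, reducible or not. For real unitary and special orthogonal Bessel pairs we deduce that the Euler–Poincaré characteristic equals the geometric multiplicity. This proves the Archimedean form of a conjecture of Prasad.

## 1. Results

### 1.1. The pairs

Let $E$ be $\mathbb R$ or $\mathbb C$, with normalized absolute value $|\cdot|$ and a nontrivial unitary additive character $\psi$. We consider three kinds of pairs $(V,W)$ of $E$-spaces.

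- **(B)** Nondegenerate quadratic spaces, or Hermitian spaces over $\mathbb C$. Here $G(V)$ is $\mathrm O(V)$ or $\mathrm U(V)$.
- **(FJ)** Symplectic spaces, or nondegenerate skew-Hermitian spaces over $\mathbb C$. Here $G(V)$ is the isometry group, replaced by its metaplectic double cover when $V$ is real symplectic. We fix the usual characters defining the Weil representations $\omega_V$.
- **(GL)** Vector spaces, with $G(V)=\mathrm{GL}(V)$.

Suppose $\dim V\ge\dim W$. In the three cases we require, respectively, a decomposition
$$V=(X\oplus X^*)\perp Ez\perp W,\qquad V=(X\oplus X^*)\perp W,\qquad V=X\oplus Ez\oplus W .$$
In the first two, $X$ and $X^*$ are dual isotropic subspaces.

Choose a basis $x_1,\dots,x_r$ of $X$, and put $x_{r+1}=z$ if $z$ is present. Let $N$ be the unipotent radical of the stabilizer of the flag $\langle x_1\rangle\subset\dots\subset X$. Put $\psi_a(n)=\psi(n_{12}+\dots+n_{a,a+1})$, where $n_{ij}$ is the coefficient of $x_i$ in $nx_j$. The group $H=G(W)\ltimes N$ has the representation
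$$\nu=\psi_r\ \ \text{(B)},\qquad \nu=\psi_{r-1}\otimes\omega_W\ \ \text{(FJ)},\qquad \nu=|{\det}_W|^{r/2}\psi_r\ \ \text{(GL)}.$$
In (FJ) with $r\geq1$, the group $N$ acts on $\omega_W$ through its Heisenberg quotient, as in [GGP, §12]. In (GL) we also allow $V=W$. Then $H=\mathrm{GL}(W)$ and $\nu=\mathcal S(W)$, with the unitarily normalized action.

For Casselman–Wallach representations $\pi$ of $G(V)$ and $\tau$ of $G(W)$, define the Schwartz homology
$$B_i(\pi,\tau)=B_i(\tau,\pi):=H_i(H,\pi\widehat\otimes\tau\widehat\otimes\nu).$$
With this symmetric notation, either space may be the larger one. When these groups are finite-dimensional, their duals are $\operatorname{Ext}^i_H(\pi\widehat\otimes\tau\widehat\otimes\nu,\mathbb C)$, and we put $\mathrm{EP}=\sum_i(-1)^i\dim B_i$.

### 1.2. Standard modules and exponents

Write $\times$ and $\rtimes$ for normalized parabolic induction; in (GL) they mean the same. For genuine metaplectic representations, $\rtimes$ includes the usual finite-order genuine character of the cover of $\mathrm{GL}_k$.

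If positive scalars $t$ act on a representation $\sigma$ of $\mathrm{GL}_k(E)$ by $|t|^{ks}$, put $s(\sigma)=s$ and $e(\sigma)=\operatorname{Re}s$. A **standard module** is a representation
$$\pi=\sigma_1\times\dots\times\sigma_a\rtimes\pi_0,\qquad e(\sigma_1)\ge\dots\ge e(\sigma_a)\ge0,$$
where the $\sigma_i$ are irreducible and essentially square-integrable, and $\pi_0$ is irreducible and tempered. In (GL) we omit $\pi_0$ and the condition $e(\sigma_a)\ge0$.

Let $P_{\min}=M_{\min}AN_{\min}$ be the stabilizer of a maximal isotropic flag, or of a full flag in (GL). Identify the character $\prod|t_i|^{\mu_i}$ of $A=\mathbb R_{>0}^n$ with $\mu\in\mathbb C^n$. The **exponents** of $\pi$ are the generalized weights of $A$ on $\delta_{P_{\min}}^{-1/2}\otimes\pi_K/\mathfrak n_{\min}\pi_K$, where $\pi_K$ is the Harish-Chandra module. Put
$$m(\pi)=\min\Big\{\tfrac1k\operatorname{Re}(\mu_1+\dots+\mu_k):\ \mu\text{ an exponent of }\pi,\ 1\le k\le n\Big\},$$
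with $\min\emptyset=+\infty$. By Casselman's criterion, $m(\pi)\ge0$ if $\pi$ is tempered.

### 1.3. The theorems

**Theorem A.** Let $(V,W)$ be any of the pairs above.

1. For all Casselman–Wallach representations $\pi,\tau$, every $B_i(\pi,\tau)$ is finite-dimensional.
2. If $\pi,\tau$ are standard modules, then $B_i(\pi,\tau)=0$ for $i>0$. In (GL), $\dim B_0(\pi,\tau)=1$. In (B) and (FJ), $B_0(\pi,\tau)\cong B_0(\pi_0,\tau_0)$, and this space has dimension at most one.
3. In (B) and (FJ), $B_i(\pi,\tau)=0$ for $i>0$ whenever $m(\pi)+m(\tau)>-\frac12$.

The constant in (3) is optimal. For $\mathrm O(2,1)\supset\mathrm O(1,1)$ we have $m(\mathbf 1)=-\frac12$ and $m(\det)=0$, while $B_1(\mathbf 1,\det)=H_1(\mathrm O(1,1),\det)=\mathbb C$.

In the next theorem, orthogonal groups are replaced by special orthogonal groups, also in the definition of $H$. Finiteness, and vanishing for standard modules, hold for these groups too (§7).

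**Theorem B.** Let $\pi,\tau$ be arbitrary Casselman–Wallach representations.

1. For Bessel pairs of real unitary or real special orthogonal groups,
$$\mathrm{EP}(\pi,\tau)=m_{\rm geom}(\Theta_{\pi\boxtimes\tau}).$$
Here $\Theta$ is the character and $m_{\rm geom}$ is the Waldspurger-type integral defined in [BP] and [L].
2. In (GL), and for complex special orthogonal and complex symplectic groups, $\mathrm{EP}(\pi,\tau)=\mathrm{Wh}(\pi)\mathrm{Wh}(\tau)$. Here $\mathrm{Wh}$ is the dimension of the space of continuous Whittaker functionals.

### 1.4. Earlier work and what is new

Wu and Zhang [WZ] treat the pair $(\mathrm{GL}_{n+1},\mathrm{GL}_n)$. They prove A(1), B(2), and the vanishing in A(2) for irreducible generic representations, which are exactly the irreducible standard modules. Their theorem on nilradical homology has since been extended to linear reductive groups by Xiao and Yu [XY], building on [CWYZ]. To my knowledge, [WZ] has remained the best Archimedean result on the branching problems considered here.

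Much is known about Archimedean Hom spaces. See [SZ] for multiplicity one, [X] and [CC] for the reduction to tempered representations, and [Ch] for standard modules of general linear groups. I claim no novelty for statements about Hom spaces.

Over $p$-adic fields, Prasad conjectured tempered Ext-vanishing and the formula B(1) in [P1, Conjecture 7.1]. R. Chen [RC] proved the vanishing for tempered Bessel pairs, and Prasad [P2] showed that it implies the formula. Vanishing for $p$-adic general linear groups is due to Chan–Savin [CSa] and Chan [Ch].

The new results are:

- finiteness and Ext-vanishing for Archimedean orthogonal, unitary, symplectic and metaplectic groups, in every corank;
- the sharp range A(3) and the formula B(1);
- for general linear groups, the extension of [WZ] to reducible standard modules and to every corank.

Several ideas are borrowed. Removing the factor of largest exponent is due to Mœglin–Waldspurger [MW]. Substitution and switching are used in [CSa] and [WZ]. Degree shifting along an embedding of smallest exponent is due to R. Chen, who obtains the embedding from the $p$-adic description of Jacquet modules by Langlands parameters. Here that input is replaced by elementary inequalities for $m(\pi)$.

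## 2. Tools

A *representation* is a Casselman–Wallach representation. A *module* is any smooth Fréchet representation of moderate growth. We use the subrepresentation theorem, Frobenius reciprocity, the Casselman–Wallach theorem and the Langlands classification freely [W]. Lie algebras are complexified, and $\mathbb N=\{0,1,2,\dots\}$.

Write $\operatorname{ind}$ for unnormalized Schwartz induction, and $\delta_S=|\det\mathrm{Ad}_S|$. The first three facts below are in [CS, §§6–8], for almost linear Nash groups.

**(T1)** The functor $\operatorname{ind}$ is exact and transitive. For a nuclear $G$-module $M'$ we have $(\operatorname{ind}_S^GM)\widehat\otimes M'=\operatorname{ind}_S^G(M\widehat\otimes M')$.

**(T2)** Schwartz homology is $(\mathfrak g,K)$-homology. In particular it has long exact sequences and vanishes above degree $\dim G$. Shapiro's lemma holds:
$$H_*(G,\operatorname{ind}_S^GM)=H_*(S,M\otimes\delta_G\delta_S^{-1}).$$

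**(T3)** (Borel's lemma.) Consider the Schwartz sections of an equivariant tempered bundle $\mathcal F$, and a closed invariant Nash submanifold $Z$ with complexified conormal bundle $\mathcal N^*$. The sections flat along $Z$ are the Schwartz sections on its complement. The quotient by them has a complete decreasing filtration. Its graded pieces are the Schwartz sections of $\mathcal F|_Z\otimes\mathrm{Sym}^l\mathcal N^*$ for $l\ge0$. We call them the *jet pieces*.

**(T4)** An exact complex of nuclear Fréchet spaces stays exact after completed tensor product with a Fréchet space. Finite-dimensional homology of a Fréchet complex is Hausdorff.

**(T5)** Let $S_0$ be a connected split solvable normal subgroup of $S$. If $H_*(\mathfrak s_0,M)=0$, then $H_*(S,M)=0$. This is the Hochschild–Serre spectral sequence.

We say a module is **built from** a class of modules if it is obtained from them by repeatedly taking extensions and inverse limits of sequences of surjections. Completed tensor product with a nuclear space respects these operations. So does $\operatorname{ind}$, by local trivialization and a partition of unity. A module built from modules with zero homology has zero homology, because a surjective inverse limit of exact complexes is exact.

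## 3. Exponents

Let $Q_k=L_kU_k$ be the stabilizer of the $k$-dimensional member of the flag defining $P_{\min}$. Then $L_k=\mathrm{GL}_k\times G(V')$, up to the metaplectic cover. On $\mathrm{GL}_k$,
$$\delta_k:=\delta_{Q_k}=|\det|^{\dim V-k-\epsilon},\tag{1}$$
where $\epsilon=1$ for quadratic spaces, $\epsilon=-1$ for symplectic spaces, and $\epsilon=0$ otherwise.

Let $A_k$ be the group of positive scalars $t$ in $\mathrm{GL}_k$. Its Lie algebra is spanned by $Y_k=(1^k,0^{n-k})$, and positive roots take values in $\frac12\mathbb N$ on $Y_k$. Define
$$\mathcal E_k(\tau)=\{\mu(Y_k):\mu\text{ an exponent of }\tau\}+\tfrac12\mathbb N,$$
and $\mathcal E_k(\tau)=\emptyset$ for $k>n$. Thus $\operatorname{Re}x\ge k\,m(\tau)$ for $x\in\mathcal E_k(\tau)$.

By Casselman's theorem on nonvanishing of coinvariants, the numbers $\mu(Y_k)$ are exactly the eigenvalues of $Y_k$ on $\delta_k^{-1/2}\otimes\tau_K/\mathfrak u_k\tau_K$. By Frobenius reciprocity and the Casselman–Wallach theorem, they are also the $x$ for which $\tau$ has a nonzero continuous functional transforming under $A_kU_k$ by $|t|^x\delta_k^{1/2}$. The exponents themselves have the same description, with $AN_{\min}$ in place of $A_kU_k$.

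For a $Q_k$-module $M$ put
$$h^x_i(M)=H_i(\mathbb CY_k\oplus\mathfrak u_k,\ M\otimes|t|^{-x}\delta_k^{-1/2}).$$

**Lemma 1.** If $\tau$ is a representation and $h_*^x(\tau)\ne0$, then $x\in\mathcal E_k(\tau)$.

For linear groups this also follows from [XY] and [HS]. We need the metaplectic case, so we give a direct proof for all our groups. Like [CHM] and [XY], it uses the Bruhat filtration.

*Proof.* Drop the index $k$ from $Q,L,U,Y,\delta$. Put $D_i=\delta^{-1/2}\otimes H_i(\mathfrak u,\tau)$. There are exact sequences
$$0\to\operatorname{coker}(Y-x\mid D_i)\to h_i^x(\tau)\to\ker(Y-x\mid D_{i-1})\to0.\tag{2}$$
By the Casselman–Osborne theorem [CO], $D_i$ is killed by an ideal of finite codimension in the centre of $\mathcal U(\mathfrak l)$. So $Y$ satisfies a polynomial equation on each $D_i$, and only finitely many $x$ have $h^x_*(\tau)\neq0$. We may therefore assume that $h_*^{x-j}(\tau)=0$ for all $j\in\frac12\mathbb Z_{>0}$. It suffices to find a nonzero continuous functional on $h_0^x(\tau)$.

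For $p>0$, let $F_p$ be the quotient of $\mathcal U(\mathfrak u)$ by its part of $Y$-weight at least $p$. It is a finite-dimensional $Q$-module, with $\mathfrak u$ acting by left multiplication and $L$ by conjugation. The weight $0$ occurs once, and the other weights lie in $\frac12\mathbb Z_{>0}$. Hence
$$h^x_*(F_p\otimes\tau)=h^x_*(\tau).\tag{3}$$

A maximal compact subgroup $K_L$ of $L$ acts on all the complexes involved, and its isotypic projections are chain maps. Call a homology group *admissible* if these projections have finite rank on it and separate its points.

*Claim.* Let $I=\operatorname{ind}_{P_{\min}}^GC$ with $C$ finite-dimensional. For large $p$, we have $h_i^x(F_p\otimes I)=0$ for $i\ge2$, and $h_1^x(F_p\otimes I)$ is admissible.

The $Q$-orbits on $G/P_{\min}$ are represented by Weyl elements $w$. The stabilizer of $w$ is $P_L\ltimes U_w$, where $P_L$ is a minimal parabolic subgroup of $L$ and $U_w=U\cap wP_{\min}w^{-1}$. The conormal space is $\mathfrak u_w$. So the jet pieces of $F_p\otimes I$ are
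$$\operatorname{ind}_{P_LU}^Q\operatorname{ind}_{P_LU_w}^{P_LU}(F_p\otimes C_l),\qquad C_l={}^wC\otimes\mathrm{Sym}^l\mathfrak u_w .$$
Since $\mathbb CY\oplus\mathfrak u$ is an ideal of $\mathfrak q$, the complex computing $h^x_*$ of this piece is induced from the complex of the inner module. By Shapiro's lemma, the inner complex has homology
$$H_*(\mathbb CY\oplus\mathfrak u_w,\ F_p\otimes C_l\otimes|t|^{b_w-x}),\tag{4}$$
where $b_w$ depends only on $w$. This is finite-dimensional. By (T1) and (T4), the homology of the piece is induced from (4), so it is admissible.

If $l$ is large, all $Y$-weights in the complex computing (4) have positive real part, so (4) vanishes. For the same reason, if $p$ is large, then for every $l$ we may replace $F_p$ by $\mathcal U(\mathfrak u)$ in (4). The module $\mathcal U(\mathfrak u)\otimes C_l$ is free over $\mathcal U(\mathfrak u_w)$. So (4) vanishes in degrees at least $2$.

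Thus $F_p\otimes I$ has a finite filtration whose quotients have $h^x_{\ge2}=0$ and admissible $h_1^x$. On such modules $h_1^x$ is left exact. This proves the claim.

Every representation $\tau'$ embeds in some $I$ as in the claim. The exact sequence
$$h^x_{i+1}(F_p\otimes I/\tau')\to h^x_i(F_p\otimes\tau')\to h^x_i(F_p\otimes I)$$
and descending induction on $i$ show that $h^x_{\ge2}(F_p\otimes\tau')=0$ for large $p$. The case $i=1$ then shows that $h_1^x(F_p\otimes\tau')$ is admissible. By (3), $h^x_{\geq2}(\tau)=0$ and $h^x_1(\tau)$ is admissible.

By (2), $Y-x$ is injective, hence invertible, on $D_i$ for $i\ge1$. So $h_1^x(\tau)=\ker(Y-x\mid D_0)$, and this space is nonzero because $h_*^x(\tau)\ne0$. Choose a $K_L$-type occurring in it. In that isotypic component of $D_0$, the generalized $x$-eigenspace is nonzero and finite-dimensional. The same component of $h_0^x(\tau)$ is then nonzero and finite-dimensional, hence Hausdorff. This gives the required functional. ∎

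**Corollary 2.** If $\tau'$ is a subquotient of $\tau$, then $m(\tau')\ge m(\tau)$.

*Proof.* For quotients, clearly $\mathcal E_k(\tau')\subset\mathcal E_k(\tau)$. Let $\tau'\subset\tau$, and let $x=\mu(Y_k)$ for an exponent $\mu$ of $\tau'$. Then $h_0^x(\tau')\ne0$, so $h_0^x(\tau)\ne0$ or $h_1^x(\tau/\tau')\ne0$. In both cases Lemma 1 gives $x\in\mathcal E_k(\tau)$. ∎

A $G(W)$-module has **type $(j,c)$** if it is $\operatorname{ind}_{Q_j}^{G(W)}M$, where $A_jU_j$ acts on $M$ by the character $|t|^c\delta_j^{1/2}$.

**Corollary 3.** If $\Pi$ has type $(j,c)$ and $-c\notin\mathcal E_j(\tau)$, then $H_*(G(W),\Pi\widehat\otimes\tau)=0$.

*Proof.* This homology is $H_*(Q_j,M\widehat\otimes\tau\otimes\delta_j^{-1})$. The complex for the normal subgroup $A_jU_j$ is the complex computing $h_*^{-c}(\tau)$, tensored with $M$. Apply Lemma 1, (T4) and (T5). ∎

### Auxiliary characters

Given finitely many representations, let $\Lambda\subset\mathbb C$ be the $\mathbb Q$-span of $1$ and the coordinates of their exponents. Characters $|\cdot|^{s_1},\dots,|\cdot|^{s_r}$ are **auxiliary** for these representations if the $s_i$ are $\mathbb Q$-linearly independent modulo $\Lambda$.

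The letters $\eta,\zeta$ denote products $|\cdot|^{s_1}\times\dots\times|\cdot|^{s_r}$ of auxiliary characters, possibly empty. New auxiliary characters are always chosen jointly independent of those already present.

Let $\sigma$ be one of the given essentially square-integrable representations, or a different auxiliary character. Then
$$|\cdot|^{s_i}\times\sigma\cong\sigma\times|\cdot|^{s_i}.\tag{5}$$
Indeed, the two sides have the same character, and they are irreducible because $s_i-s(\sigma)\notin\frac12\mathbb Z$. This is Speh's criterion, recalled in [WZ, §5.2].

**Lemma 4.**

1. Let $\sigma$ be essentially square-integrable. Then $m(\sigma\rtimes\rho)\ge\min(-|e(\sigma)|,\,m(\rho))$.
2. Let $\zeta=|\cdot|^{s_1}\times\dots\times|\cdot|^{s_r}$ be auxiliary for a collection containing $\tau$. Then the exponents of $\zeta\rtimes\tau$ have coordinates in $\Lambda+\sum\mathbb Zs_i$, and $\mathcal E_k(\zeta\rtimes\tau)\cap\Lambda\subset\mathcal E_k(\tau)$.

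*Proof.* Let $Q=LU$ be a standard parabolic subgroup and $\xi$ a representation of $L$. We first show that every exponent of the representation induced from $\xi$ has the form
$$\mu=w\lambda+\beta.\tag{6}$$
Here $\lambda$ is an exponent of $\xi$, the Weyl element $w$ keeps the positive roots of $L$ positive, and $\beta$ is a sum of positive roots.

Such elements $w$ represent the $AN_{\min}$-orbits on $G/Q$. A continuous functional realizing $\mu$ induces a nonzero equivariant functional on a jet piece of some orbit. The conormal space at $w$ is $\mathfrak n_{\min}\cap w\mathfrak u$, whose weights are positive roots.

Let $\varrho=\varrho_L+\varrho_U$ be the half-sum of the positive roots. The roots in the tangent space of the orbit sum to $\varrho-w\varrho$. Apply Shapiro's lemma in degree zero, and filter the symmetric power of the conormal space by weights. We obtain an exponent $\lambda$ of $\xi$ with
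$$\mu+\varrho=w(\lambda+\varrho_L)+w\varrho_U+\beta+(\varrho-w\varrho).$$
This is (6).

Consequently $\mu(Y_k)\in\lambda(y)+\frac12\mathbb N$, where $y=w^{-1}Y_k$. The vector $y$ is dominant for $L$ and has exactly $k$ nonzero entries, all equal to $\pm1$. On the last block of $L$ it is $0$ or some $Y_j$. (For a split even orthogonal block the last entry may be $-1$. An element of the full orthogonal group changes this sign and preserves the exponents.)

For (1), the vector $y$ is $(1^a,0,\dots,0,(-1)^b)$ on the block of $\sigma$. By Casselman's criterion, this block contributes at least $(a-b)e(\sigma)\ge-(a+b)|e(\sigma)|$ to $\operatorname{Re}\lambda(y)$. If $k>a+b$, the other block contributes at least $(k-a-b)m(\rho)$.

The first assertion of (2) follows from (6). If $\mu(Y_k)\in\Lambda$, then independence of the $s_i$ forces $y$ to vanish on the auxiliary coordinates. This gives the second assertion. ∎

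In particular, if $\eta$ and $\zeta$ are jointly auxiliary for $\tau$, then $\eta$ is auxiliary for $\zeta\rtimes\tau$.

**Lemma 5.** Let $\pi$ be irreducible with $m(\pi)<\infty$. Then $\pi$ embeds in some $\sigma\rtimes\rho$, where $\sigma$ and $\rho$ are irreducible, $\sigma$ is essentially square-integrable, $e(\sigma)=m(\pi)$, and $m(\rho)\ge m(\pi)$.

*Proof.* Put $s=m(\pi)$. Let $k$ be the smallest index at which the minimum defining $s$ is attained. The module $\delta_k^{-1/2}\otimes\pi_K/\mathfrak u_k\pi_K$ has an irreducible quotient $\sigma\boxtimes\rho$ with $e(\sigma)=s$. Frobenius reciprocity gives the embedding.

If $\lambda$ and $\lambda'$ are exponents of $\sigma$ and $\rho$, then $(\lambda,\lambda')$ is an exponent of $\pi$. Minimality of $k$ gives $\operatorname{Re}\lambda(Y_j)>js$ for $1\le j<k$. By Casselman's criterion, $\sigma$ is essentially square-integrable. Also $ks+\operatorname{Re}\lambda'(Y_j)\ge(k+j)s$ for all $j$, so $m(\rho)\ge s$. ∎

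## 4. Removing a factor in a basic pair

Put $\kappa=1$ in (B) and (GL), and $\kappa=0$ in (FJ). Call the ordered pair $(V,W)$ **basic** if $\dim V=\dim W+\kappa$.

Let $P_k\subset\mathrm{GL}_k$ be the mirabolic subgroup, which fixes the last coordinate form. Let $Z_k$ be the upper unitriangular group, and put $\mathcal G_k=\operatorname{ind}_{Z_k}^{P_k}\psi_{k-1}$. For $1\le j<k$, a $P_k$-module has **type $(j,c)$** if it is $\operatorname{ind}_{P_k\cap Q_j}^{P_k}M$, where $A_jU_j$ acts on $M$ by $|t|^{c+j(k-1-j)/2}$.

The next lemma is a coarse form of the Bernstein–Zelevinsky filtration of [WZ].

**Lemma 6.** Let $\sigma$ be either (i) $|\cdot|^{s_1}\times\dots\times|\cdot|^{s_k}$, or (ii) an irreducible essentially square-integrable representation of $\mathrm{GL}_k$. Then $\sigma|_{P_k}$ contains $\mathcal G_k$ as a closed submodule. The quotient is built from modules of types $(j,c)$ satisfying
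$$\begin{aligned}&\text{(i)}\quad c\in\textstyle\sum_{i\in J}s_i+\mathbb Q\ \text{ for some }J\ne\emptyset;\\ &\text{(ii)}\quad c\in j\big(s(\sigma)+\tfrac12\big)+\tfrac12\mathbb N.\end{aligned}\tag{7}$$

*Proof.* The case $k=1$ is trivial. For $k\ge2$, realize a principal series $\chi\times\sigma'$ on the space of lines in $E^k$.

The lines in $E^{k-1}$ form the closed $P_k$-orbit, and the conormal space at such a line is the line itself. So the $l$-th jet piece has type $(1,\ s(\chi)+\frac12+l/[E:\mathbb R])$.

The open orbit is $E^{k-1}$, on which the unipotent radical of $P_k$ acts by translations. Take the Fourier transform in this variable. The jet pieces at the origin have types
$$\big(k-1,\ (k-1)(s(\sigma')+\tfrac12)+l/[E:\mathbb R]\big).$$
The functions flat at the origin form the module
$$\operatorname{ind}_{P_{k-1}\ltimes E^{k-1}}^{P_k}\big(\sigma'|\det|^{1/2}\otimes\psi\big),$$
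where $\psi$ is evaluated on the last coordinate. As a functor of the $P_{k-1}$-module $\sigma'$, this takes $\mathcal G_{k-1}$ to $\mathcal G_k$ and preserves each type $(j,c)$. Induction on $k$ proves (i).

In (ii), only $\mathrm{GL}_2(\mathbb R)$ remains. There $\sigma=(\chi\times\chi')/F$, with $s(\chi)=s(\sigma)-p/2$ and $s(\chi')=s(\sigma)+p/2$ for an integer $p\ge1$. The subspace $F$ consists of the binary forms of degree $p-1$. It maps isomorphically onto the jets of order less than $p$ at the closed point. So $\sigma|_{P_2}$ is the submodule of sections vanishing there to order at least $p$. By the computation above, its pieces other than $\mathcal G_2$ have $c\in s(\sigma)+\frac{p+1}2+\mathbb N$. ∎

**Proposition 7.** Let $(V,W)$ be basic. Let $\sigma\rtimes\rho$ be a representation of $G(V)$, and $\tau'$ a representation of $G(W)$. Then
$$B_*(\sigma\rtimes\rho,\tau')\cong B_*(\rho,\tau')$$
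in each of the following cases.

- (i) $\sigma$ is a product of characters auxiliary for $\tau'$.
- (ii) $\sigma$ is irreducible and essentially square-integrable, $\tau'=\zeta\rtimes\tau$ with $\zeta$ auxiliary for $\sigma$ and $\tau$, and $e(\sigma)+m(\tau)>-\frac12$.

*Proof.* Let $\sigma$ live on $\mathrm{GL}_k$ and $\rho$ on $G(V')$. Let $\Pi$ be the restriction of $\sigma\rtimes\rho$ to $G(W)$, tensored with $\omega_V$ in (FJ). We shall find a closed submodule $\Gamma\subset\Pi$ such that:

- (a) $H_*(G(W),\Gamma\widehat\otimes\tau')=B_*(\rho,\tau')$;
- (b) $\Pi/\Gamma$ is built from modules of types $(j,c)$ satisfying (7), with $1\le j\le k$.

By Corollary 3 this suffices, once we know that $-c\notin\mathcal E_j(\tau')$. In case (i), $c\notin\Lambda$ while $\mathcal E_j(\tau')\subset\Lambda$. In case (ii), $c\in\Lambda$. So by Lemma 4(2), $-c\in\mathcal E_j(\tau')$ would give
$$j\,m(\tau)\le-\operatorname{Re}c\le-j\big(e(\sigma)+\tfrac12\big),$$
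contrary to the hypothesis.

Put $d=\dim W$ and $b=(d+1-k-\epsilon)/2$. All normalizations below follow from (1) and the identities
$$b=\frac{d-k-\epsilon}2+\frac12,\qquad b+\frac{k-1-j}2=\frac{d-j-\epsilon}2.\tag{8}$$

**Case (B).** Write $V=W\perp Ev$. The module $\Pi$ consists of sections over the isotropic $k$-spaces $X\subset V$, with fibre $\sigma|\det|^b\otimes\rho$. By Witt's theorem, $G(W)$ has at most two orbits.

The closed orbit $\{X\subset W\}$, which may be empty, is the transverse zero locus of the section $\langle\cdot,v\rangle|_X$. Its conormal space is therefore $X$. By (8), its jet pieces have types $(k,\ k(s(\sigma)+\frac12)+l/[E:\mathbb R])$. These satisfy (7).

A point of the open orbit is $X=X'\oplus E(v+z)$, where
$$W=(X'\oplus X'^*)\perp Ez\perp V',\qquad\dim X'=k-1.$$
Its stabilizer is $S=(\mathrm{GL}(X')\times G(V'))\ltimes U_{k-1}$, with $U_0=1$. The action on $X$ and on $X^\perp/X$ maps $S$ onto $P_k\times G(V')$. The open orbit contributes $\operatorname{ind}_S^{G(W)}(\sigma|\det|^b\otimes\rho)$, to which we apply Lemma 6.

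The preimage of $Z_k\times G(V')$ in $S$ is the Bessel subgroup $H$ of $(W,V')$, and $\psi_{k-1}$ pulls back to $\nu$. So $\mathcal G_k$ gives the submodule $\Gamma=\operatorname{ind}_H^{G(W)}(\rho\otimes\nu)$. Since $H$ is unimodular, Shapiro's lemma gives (a).

For $j<k$, the preimage of $(P_k\cap Q_j)\times G(V')$ lies in the parabolic subgroup $Q_j$ of $G(W)$, and contains its normal subgroup $A_jU_j$. For a $P_k$-module of type $(j,c)$, this subgroup acts on the inducing module by $|t|^c\delta_j^{1/2}$, by (8). Induction in stages gives a $G(W)$-module of type $(j,c)$. This proves (b).

**Case (FJ).** Here $V=W$ and $\Pi=\operatorname{ind}_{Q_k}^{G(V)}(\sigma\delta_k^{1/2}\otimes\rho\otimes\omega_V)$. Let $X$ be the isotropic space defining $Q_k$. We use the mixed model $\omega_V=\mathcal S(X^*,\omega_{V'})$.

In this model, $\mathrm{GL}(X)$ acts by linear substitution, multiplied by $|\det|^{1/2}$ and by a unitary character trivial on all $A_j$. The group $U_k$ acts fibrewise. It acts trivially over $0$, and through the Heisenberg quotient over the last coordinate form. The total power of $|\det|$ on the fibre is again $b$.

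The jet pieces at $0\in X^*$ therefore have the same types as those of the closed orbit in (B). The complement of $0$ is one $Q_k$-orbit, with stabilizer $S=(P_k\times G(V'))\ltimes U_k$. It contributes
$$\operatorname{ind}_S^{G(V)}(\sigma|\det|^b\otimes\rho\otimes\omega_{V'}),$$
up to the unitary twist, which changes neither $\mathcal G_k$ nor the types.

The submodule $\mathcal G_k$ gives $\Gamma=\operatorname{ind}_H^{G(V)}(\rho\widehat\otimes\nu)$, where $(H,\nu)$ is the Fourier–Jacobi datum of $(V,V')$. This proves (a). For $j<k$, the group $U_j$ has trivial image in the Heisenberg quotient. So (b) follows exactly as in (B).

**Case (GL).** Write $V=W\oplus Ev$. The module $\Pi$ consists of sections over the $k$-spaces $X\subset V$, with fibre $\sigma|\det|^b\otimes\rho|\det|^{-k/2}$. The locus $\{X\subset W\}$ has conormal space $X$ and is treated as in (B).

Its complement is one orbit of the mirabolic group $P=\mathrm{GL}(W)\ltimes W$. Take the base point $X=X'\oplus Ev$, where $W=X'\oplus V'$. Its stabilizer in $P$ maps onto $P_k\times\mathrm{GL}(V')$, and we apply Lemma 6.

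A piece of type $(j,c)$ gives a $P$-module induced from $Q_j\ltimes W$. By (8), $A_jU_j$ acts on the inducing module by $|t|^c\delta_j^{1/2}$. So the restriction to $\mathrm{GL}(W)$ has type $(j,c)$, which proves (b).

The submodule coming from $\mathcal G_k$ restricts to
$$\Gamma=\operatorname{ind}_{R}^{\mathrm{GL}(W)}\big(\psi_{k-2}\otimes\mathcal S(V')\widehat\otimes\rho|\det|^{-k/2}\big),$$
where $R=(Z_{k-1}\times\mathrm{GL}(V'))\ltimes\operatorname{Hom}(V',X')$. Here $\mathrm{GL}(V')$ acts on $\mathcal S(V')$ by substitution. An element $u\in\operatorname{Hom}(V',X')$ acts by multiplication by $\psi\circ u_{k-1}$, where $u_{k-1}$ is the last row of $u$.

For $k=1$, this says $\Gamma=\rho\widehat\otimes\nu$, which gives (a). For $k\ge2$, the Fourier transform on $V'$ turns the multiplications into translations and contributes a factor $|\det|$. Thus
$$\Gamma=\operatorname{ind}_H^{\mathrm{GL}(W)}(\psi_r\otimes\rho|\det|^{-r/2}),\qquad r=k-2,$$
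where $H\subset R$ is defined by $u_{k-1}=0$. This is the group attached to $(W,V')$ in §1.1. Since $\delta_H^{-1}=|\det|^r$, Shapiro's lemma gives (a). ∎

## 5. Bessel and Fourier–Jacobi pairs

In this section we are in case (B) or (FJ), and either space may be the larger one.

**Lemma 8.** If $\eta$ is auxiliary for $\pi$ and $\tau$, then $B_*(\eta\rtimes\pi,\tau)\cong B_*(\pi,\tau)$.

*Proof.* Let $\pi$ live on $V$ and $\tau$ on $W$, and let $\eta$ have $r$ factors.

*Step 1.* Suppose $\dim V+2r\le\dim W+\kappa$. Choose $\eta'$ so that $(\eta'\times\eta\rtimes\pi,\tau)$ lives on a basic pair. By Proposition 7(i), its homology is isomorphic both to $B_*(\eta\rtimes\pi,\tau)$ and to $B_*(\pi,\tau)$.

*Step 2.* In general we may assume $\eta=|\cdot|^s$, by induction on $r$. By Step 1 and parity, we may assume $\dim V\ge\dim W+\kappa$. Choose $\zeta$ so that $\zeta\rtimes\tau$ lives on a space of dimension $\dim V+\kappa$. By Step 1 with the roles exchanged, replacing $\tau$ by $\zeta\rtimes\tau$ changes neither side of the assertion. So assume $\dim W=\dim V+\kappa$.

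In (B), the pair $(\eta\rtimes\pi,\tau)$ is now basic, and Proposition 7(i) applies.

*Step 3.* In (FJ) we now have $W=V$. The representation $\eta\rtimes\pi$ consists of sections over the isotropic lines $\ell'$ in $V^+=(\ell\oplus\ell^*)\perp V$. The group $H=G(V)\ltimes N$ fixes $\ell$ pointwise, and $N$ is the Heisenberg group of $V$. There are at most three $H$-orbits.

*The open orbit $\ell'\not\perp\ell$.* Its stabilizer is $G(V)$ and its fibre is $\pi$. By Shapiro's lemma it contributes $B_*(\pi,\tau)$. It remains to show that the jet pieces of the other orbits contribute nothing.

*The point $\ell'=\ell$.* The centre of $N$ acts unipotently on each jet piece, trivially on $\tau$, and by a nontrivial character on $\omega_V$. The homology vanishes by (T5).

*The orbit $\ell'\perp\ell$, $\ell'\neq\ell$.* Take $\ell'\subset V$ as base point, and let $A_1U_1\subset G(V)$ be attached to $\ell'$. The stabilizer has the normal subgroup $A_1U_1\ltimes\ell'$, where $\ell'$ is viewed inside $N$. Indeed, this is its intersection with the analogue of $A_1U_1$ in $G(V^+)$. On the fibre of a jet piece, $U_1\ltimes\ell'$ acts trivially and $A_1$ acts by $|t|^{s+q}$ with $q\in\mathbb Q$.

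In the mixed model $\omega_V=\mathcal S(\ell'^*,\omega_{V'})$, the Lie algebra of $\ell'$ acts by multiplication by linear forms. Its Koszul complex resolves evaluation at $0$. So the $\ell'$-homology of $\omega_V$ is $\omega_{V'}$ in degree zero, with $A_1U_1$ acting by $|t|^{1/2}$. The remaining $A_1U_1$-homology is computed by the complex for $h_*^x(\tau)$ with $x\in-s+\mathbb Q$, tensored with a Fréchet space. Since $x\notin\Lambda$, it vanishes by Lemma 1 and (T4). Now apply (T5). ∎

**Proposition 9.** Let $\sigma$ be irreducible and essentially square-integrable, with $e(\sigma)+m(\tau)>-\frac12$. Then $B_*(\sigma\rtimes\rho,\tau)\cong B_*(\rho,\tau)$ for every representation $\rho$.

*Proof.* Choose $\eta,\zeta$ so that $(\eta\times\sigma\rtimes\rho,\ \zeta\rtimes\tau)$ lives on a basic pair. Then
$$B_*(\sigma\rtimes\rho,\tau)\cong B_*(\sigma\times\eta\rtimes\rho,\ \zeta\rtimes\tau)\cong B_*(\eta\rtimes\rho,\ \zeta\rtimes\tau)\cong B_*(\rho,\tau).$$
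The first step uses Lemma 8 and (5), the second Proposition 7(ii), and the third Lemma 8. ∎

### Proof of Theorem A(3)

Call $(\pi,\tau)$ *good* if $m(\pi)+m(\tau)>-\frac12$. We prove by induction on $\dim V+\dim W$ that good pairs have $B_{>0}=0$, and that irreducible good pairs have $\dim B_0\le1$.

If both spaces are anisotropic, then $H$ is compact, so $B_{>0}=0$. The bound on $B_0$ is the classical branching rule in (B). In (FJ) it is Pieri's rule, since the Weil representation of a compact unitary group is, up to twist and duality, the sum of the symmetric powers.

Otherwise, fix $(V,W)$ and use descending induction on $i\ge1$. Suppose $B_{i+1}$ vanishes on all good pairs; this holds for large $i$. By Corollary 2, it suffices to prove $B_i(\pi,\tau)=0$ for irreducible good pairs. By symmetry assume
$$s:=m(\pi)\le m(\tau).$$
Then $s<\infty$. Lemma 5 gives an embedding $\pi\hookrightarrow I=\sigma\rtimes\rho$ with $e(\sigma)=s$ and $m(\rho)\ge s$.

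By Proposition 9, $B_*(I,\tau)\cong B_*(\rho,\tau)$. The pair $(\rho,\tau)$ is good, irreducible and of smaller total dimension. Hence $B_{>0}(I,\tau)=0$ and $\dim B_0(I,\tau)\le1$.

By Lemma 4(1) and Corollary 2, $m(I/\pi)\ge-|s|$. If $s\le0$, then $-|s|+m(\tau)>-\frac12$ by hypothesis. If $s>0$, then $-|s|+m(\tau)\ge0$ because $s\le m(\tau)$. So $(I/\pi,\tau)$ is good. The exact sequence
$$B_{i+1}(I/\pi,\tau)\to B_i(\pi,\tau)\to B_i(I,\tau)$$
now gives $B_i(\pi,\tau)=0$, completing the descending induction. With $i=0$, the same sequence embeds $B_0(\pi,\tau)$ in $B_0(I,\tau)$. This proves the bound. ∎

### Proof of Theorem A(2) in (B) and (FJ)

Among the general linear factors of $\pi$ and $\tau$, choose one with $e(\sigma)$ maximal. By symmetry we may take it to be the first factor of $\pi$, so $\pi=\sigma\rtimes\rho$ with $\rho$ standard.

Lemma 4(1) and $m(\tau_0)\ge0$ give $m(\tau)\ge-e(\sigma)$. So $B_*(\pi,\tau)\cong B_*(\rho,\tau)$ by Proposition 9. Repeating this gives $B_*(\pi,\tau)\cong B_*(\pi_0,\tau_0)$. The last pair is irreducible and good. ∎

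## 6. General linear groups

We prove Theorem A(2) in (GL). Let $\pi,\tau$ be standard modules, and suppose that $\pi$ lives on the space of smaller or equal dimension. By Proposition 7(i), $B_*(\pi,\tau)\cong B_*(\eta\times\pi,\tau)$, where $\eta$ is chosen to make the second pair basic. It therefore suffices to prove the following.

*If $\pi,\tau$ are standard and $(\Pi,T)=(\eta\times\pi,\ \zeta\times\tau)$ lives on a basic pair, then $B_*(\Pi,T)$ is $\mathbb C$ in degree zero and vanishes in other degrees.*

Two operations preserve both this class of pairs and the homology.

- *Switching.* Replace $(\Pi,T)$ by $(\eta'\times T,\Pi)$, where $\eta'$ has two factors. The homology is unchanged by Proposition 7(i).
- *Transpose inverse.* This automorphism preserves $\mathrm{GL}_n\subset\mathrm{GL}_{n+1}$. It takes $\sigma_1\times\dots\times\sigma_a$ to $\sigma_a^\vee\times\dots\times\sigma_1^\vee$, so it preserves standard modules and negates all $e(\sigma_i)$. The auxiliary characters return to the front by (5).

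We induct on the total number of factors of $\pi$ and $\tau$. If there are none, all characters are auxiliary. Proposition 7(i) removes two of them from the larger group. Repeating this, we reach $(\mathrm{GL}_1,\mathrm{GL}_0)$, where the statement is clear.

Otherwise choose a factor with $|e(\sigma)|$ maximal. By the two operations, we may assume that it is the first factor of $\pi=\sigma\times\rho$ and that $e(\sigma)\ge0$. Lemma 4(1) gives $m(\tau)\ge-e(\sigma)$. By (5) and the two parts of Proposition 7,
$$B_*(\Pi,T)\cong B_*(\eta\times\rho,T)\cong B_*(\eta''\times\eta\times\rho,T),$$
where $\eta''$ lives on the same group as $\sigma$. The last pair is in our class and has one fewer non-auxiliary factor. ∎

## 7. Finiteness and the Euler–Poincaré formula

### Special orthogonal groups

Let $\pi,\tau$ be representations of $\mathrm{SO}(V)$ and $\mathrm{SO}(W)$. On the odd-dimensional space, extend the representation to $\mathrm O=\mathrm{SO}\times\{\pm1\}$ with $-1$ acting trivially. On the even-dimensional space, induce it to $\mathrm O$. The resulting module for $\mathrm O(W)\ltimes N$ is induced from the original module for $\mathrm{SO}(W)\ltimes N$. So the homology is unchanged.

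Up to conjugation by the full orthogonal group, a standard module of a special orthogonal group has the form in §1.2. Both operations take it to $\sigma_1\times\dots\times\sigma_a\rtimes\widetilde\pi_0$, where $\widetilde\pi_0$ is a finite direct sum of irreducible tempered representations. Moreover, $\widetilde\pi_0$ does not change when the $\sigma_i$ are twisted by powers of $|\det|$.

Theorem A(2) therefore shows that standard modules of special orthogonal groups have $B_{>0}=0$. It also shows that $\dim B_0$ is finite and independent of the numbers $e(\sigma_i)$ in the standard range.

### Proof of Theorem A(1)

We use the Langlands classification, with $\mathrm{SO}$ in place of $\mathrm O$. Every irreducible representation is a quotient of a standard module whose other constituents have the same infinitesimal character and strictly smaller Langlands parameter. There are finitely many irreducible representations with a given infinitesimal character.

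In each variable, if two terms of a short exact sequence have finite-dimensional $B_*$, so does the third. Start with pairs of standard modules, and induct on the Langlands parameter, first in $\pi$ and then in $\tau$. This proves finiteness for all representations.

Finally, the homology for $\mathrm O(W)\ltimes N$ is a direct summand of that for $\mathrm{SO}(W)\ltimes N$. This covers the full orthogonal groups. ∎

### Proof of Theorem B

The same induction shows that standard modules span the Grothendieck group. Both sides of each formula are additive in $\pi$ and in $\tau$; for $\mathrm{Wh}$, see [CHM]. So we may assume that $\pi,\tau$ are standard.

For (2), standard modules of general linear groups have $\mathrm{Wh}=1$, and $\mathrm{EP}=1$ by Theorem A(2). For the complex groups we may take $\pi,\tau$ to be principal series in standard order. Again $\mathrm{Wh}=1$. Theorem A(2) reduces their homology to that of characters on spaces of dimensions $(1,0)$ or $(0,0)$, so $\mathrm{EP}=1$.

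For (1), let $G$ be the product of the two groups and $D^G$ its Weyl discriminant. We use two facts from [BP] and [L].

- The linear form $m_{\rm geom}(\Theta)$ depends only on the regular nilpotent germs of $\Theta$ at elements $x$ of compact tori. These germs are determined by $D^G(xe^Z)^{1/2}\Theta(xe^Z)$ modulo $O(|Z|)$, for small regular $Z$ in the real Lie algebra of the centralizer of $x$.
- If $\Pi$ is tempered, then $m_{\rm geom}(\Theta_\Pi)=\dim\operatorname{Hom}_H(\Pi\otimes\nu,\mathbb C)$.

Write $\Pi=\pi\boxtimes\tau=\operatorname{Ind}_{LU}^G(\xi\otimes\chi)$, where $\xi$ is tempered and $\chi$ is a product of real powers of $|\det|$. Put $\Pi_0=\operatorname{Ind}_{LU}^G\xi$. It is tempered, and it is also a standard module in our sense. By Theorem A(2) and its special orthogonal version,
$$\mathrm{EP}(\Pi)=\mathrm{EP}(\Pi_0)=\dim B_0(\Pi_0)=m_{\rm geom}(\Theta_{\Pi_0}).$$

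It remains to compare germs. For strongly regular $g$, the induced character formula gives
$$D^G(g)^{1/2}(\Theta_\Pi-\Theta_{\Pi_0})(g)=\sum_yD^L(y)^{1/2}\Theta_\xi(y)\,(\chi(y)-1),$$
where $y$ runs over the $L$-classes contained in the $G$-class of $g$.

Take $g=xe^Z$ with $x$ in a compact torus. The eigenvalues of each $y$ have modulus $1+O(|Z|)$, so $\chi(y)-1=O(|Z|)$. The function $(D^L)^{1/2}\Theta_\xi$ is locally bounded by Harish-Chandra's theorem. Hence the sum is $O(|Z|)$, and $m_{\rm geom}(\Theta_\Pi)=m_{\rm geom}(\Theta_{\Pi_0})$. ∎
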